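\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\boB}{\mathcal{B}}
\newcommand{\boD}{\mathcal{D}}
\newcommand{\boE}{\mathcal{E}}
\newcommand{\boF}{\mathcal{F}}
\newcommand{\boG}{\mathcal{G}}
\newcommand{\boL}{\mathcal{L}}
\newcommand{\boS}{\mathcal{S}}
\newcommand{\boV}{\mathcal{V}}
\newcommand{\boX}{\mathcal{X}}
\newcommand{\boY}{\mathcal{Y}}
\newcommand{\en}{\mathfrak{e}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remarks}{Remarks}
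\numberwithin{equation}{section}

\begin{document}
\title{Soliton resolution along subsonic paths for the Landau-Lifshitz equation with a generic easy-plane anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the solutions of arbitrary finite energy to the one-dimensional Landau-Lifshitz equation
$$\partial_t m + m \times \big( \partial_{xx} m - \nabla V(m) \big) = 0,$$
where the anisotropy energy $V : \S^2 \to \R$ is smooth and minimal on the equator. For a generic $V$, in the sense of Baire, we prove that an observer who moves more slowly than sound sees only solitons and constant states in the long run. The convergence holds locally in the energy norm, outside a set of times of density zero. We also prove that solitons and constants are the only solutions which radiate no energy out of a subsonic cone. Hence there are no subsonic breathers and no elastic collisions of subsonic solitons. We make no smallness, decay or spectral assumption. The limit profiles are constructed from an invariant measure, and we show that they decay exponentially by combining the monotonicity of the momentum with its quantization. The Liouville theorem then comes from the fact that a weak point singularity of $V$ is incompatible with exponential decay.
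\end{abstract}

\section{Introduction}

This paper deals with the long-time behaviour of large solutions $m = (m_1,m_2,m_3) : \R \times \R \to \S^2$ to the Landau-Lifshitz equation
\begin{equation}
\label{LL}\tag{LL}
\partial_t m + m \times \big( \partial_{xx} m - \nabla V(m) \big) = 0.
\end{equation}
The unknown is the magnetization of a ferromagnetic chain \cite{LL, KIK}, the function $V$ is the anisotropy energy, and $\nabla$ is the gradient on the sphere. We consider easy-plane anisotropies, by which we mean that
\begin{equation}
\label{easy}
V(m) > 0 \quad \text{for } m_3 \neq 0, \qquad V(m) = \tfrac12 m_3^2 + O(|m_3|^3).
\end{equation}
This is the class of potentials considered in \cite{GR}, after \cite{SZ}, when the vacuum manifold is the equator. The quadratic anisotropy $V = m_3^2/2$ gives a completely integrable equation.

To allow for the symmetries of the material, we fix a finite subgroup $\boG$ of $O(3)$ which preserves the equator. It may be trivial. We denote by $\boV$ the set of $\boG$-invariant functions $V \in C^\infty(\S^2)$ which satisfy \eqref{easy}. This is an open subset of a closed affine subspace of $C^\infty(\S^2)$, hence a Baire space.

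The energy associated with \eqref{LL} is
$$E(m) := \int_\R \en, \qquad \en := \tfrac12 |\partial_x m|^2 + V(m).$$
Linear waves about a constant state of the equator have the dispersion relation $\omega^2 = k^2 + k^4$. Their group speed is therefore at least $1$, which is the speed of sound. Solitons are the non-constant finite energy solutions of the form $u(x - ct)$. Their profiles solve
\begin{equation}
\label{TW}\tag{TW}
u \times \big( u'' - \nabla V(u) \big) = c\, u'.
\end{equation}
We write $\boS_\sigma$ for the set of all finite energy solutions to \eqref{TW} with $|c| \leq \sigma$, constants included.

For the quadratic anisotropy, Bahri \cite{Bahri1} proved that a solution which starts close to a soliton with non-zero speed converges weakly to a soliton when it is observed along a suitable subsonic path. Our aim is to describe what is seen along subsonic paths when the initial datum is arbitrary. We use the distance
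$$d(u, \tilde u) := \sum_{k \geq 1} 2^{-k} \min \big\{ 1, \| u - \tilde u \|_{H^1(-k,k)} \big\}.$$
Finite energy solutions are defined in Subsection \ref{sub:frame}. They are global, and there is at least one for every initial datum of finite energy. Here is our main result.

\begin{thm}
\label{thm:main}
There exists a dense $G_\delta$ subset $\boV_*$ of $\boV$ with the following property. Let $V \in \boV_*$ and $0 \leq \sigma < 1$. For any finite energy solution $m$ to \eqref{LL} and any $\sigma$-Lipschitz function $y : \R \to \R$, we have
\begin{equation}
\label{eq:main}
\frac1T \int_0^T d \big( m(\cdot + y(t), t), \boS_\sigma \big) \, dt \to 0,
\end{equation}
as $T \to +\infty$. The convergence is uniform with respect to $y$, and to the solutions $m$ whose energy is below any given bound.
\end{thm}

In particular, there are profiles $u_t \in \boS_\sigma$ and radii $r(t) \to + \infty$ such that
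$$\big\| m(\cdot + y(t), t) - u_t \big\|_{H^1(-r(t), r(t))} \to 0,$$
as $t \to +\infty$ outside a set of density zero. The path $y$ may depend on the solution, so that it can follow any part of it which travels at subsonic speed. The choice $\sigma = 0$ gives the local attraction of all solutions to the stationary states, in the same sense.

The same set $\boV_*$ enjoys a rigidity property at all energies.

\begin{thm}
\label{thm:rigid}
Let $V \in \boV_*$, and let $m$ be a finite energy solution. Assume that, for some $0 \le \sigma < 1$,
$$\int_{|x| \geq \sigma |t|} \en(x,t) \, dx \to 0,$$
as $t \to \pm \infty$. Then $m$ is a constant or a soliton with speed $|c| \leq \sigma$.
\end{thm}

Thus, there is no breather with subsonic speed, and no collision of subsonic solitons can take place without radiation. Finally, no time needs to be discarded when the large part of the solution has a bounded width.

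\begin{thm}
\label{thm:alltimes}
Let $V \in \boV_*$ and $0 \leq \sigma < 1$. There exists $\delta > 0$ with the following property. Let $m$ be a finite energy solution such that
$$|m_3(x,t)| \leq \delta \quad \text{for } t \geq 0 \text{ and } |x - y(t)| \geq r_0,$$
for some $\sigma$-Lipschitz function $y$ and some $r_0 > 0$. Then any sequence $t_n \to +\infty$ has a subsequence along which $m(\cdot + y(t_n), \cdot + t_n)$ converges to a constant or a soliton, locally uniformly and in $L^2_{\rm loc}(\R, H^1_{\rm loc}(\R))$.
\end{thm}

\begin{remarks}
$(i)$ Some condition on $V$ is needed. Theorem \ref{thm:rigid} is false for the quadratic anisotropy, which has exact multi-solitons and breathers \cite{BBI, KIK}.\\
$(ii)$ The hypothesis of Theorem \ref{thm:alltimes} is of the kind provided by orbital stability. However, nothing is required of $m$ in the region $|x - y(t)| \leq r_0$, and $r_0$ is arbitrary.\\
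$(iii)$ Solitons are not destroyed by genericity. For instance, if $\boG$ contains the reflection in the plane $x_2 = 0$, every $V \in \boV$ has the black soliton $(\cos \vartheta, 0, \sin \vartheta)$, where $\vartheta' = \sqrt{2V}$ and $\vartheta$ runs from $0$ to $\pi$.\\
$(iv)$ Theorem \ref{thm:main} is not the full soliton resolution conjecture. It says nothing about structures which travel at sonic or supersonic speed, and it gives convergence to a set of solitons rather than to a single one. Moreover, the axially symmetric anisotropies form a meagre subset of $\boV$, and we do not know whether our results hold generically among them.
\end{remarks}

For the quadratic anisotropy, the orbital stability of chains of solitons is due to de Laire and Gravejat \cite{dLG}, and their asymptotic stability to Bahri \cite{Bahri1, Bahri2}. The latter works follow the method of Martel and Merle \cite{MM}, as adapted to the Gross-Pitaevskii equation in \cite{BGS, GS}. More recently, Holmer and Zhang \cite{HZ} described the radiation around the dark solitons of the Gross-Pitaevskii equation. The asymptotic stability of domain walls in chiral ferromagnets was proved by Ibrahim, Melcher and Shimizu \cite{IMS}, and by Li, Wang and Zhao \cite{LWZ}. All these results are perturbative. To our knowledge, large solutions of these one-dimensional models have been described only by inverse scattering (see e.g. \cite{CJ, DIP}).

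That the solutions of a \emph{generic} translation invariant Hamiltonian equation should be attracted to the solitons is a conjecture of Komech (see \cite{KK}). Among the large data results for non-integrable equations, we mention the compact attractor of Tao \cite{Tao} for Schr\"odinger equations in high dimensions, and the resolution theorem of Duyckaerts, Kenig and Merle \cite{DKM} for the radial energy-critical wave equation. The latter rests on a classification of the non-radiative solutions, of which Theorem \ref{thm:rigid} is an analogue.

We keep the scheme of \cite{MM, BGS, Bahri1}: construct limit profiles, show that they are localized and smooth, and classify them. We take from \cite{BGS, dLG, Bahri1} the monotonicity of the momentum, and from \cite{Bahri1} the use of a Hasimoto transform together with weighted estimates in the spirit of Kenig, Ponce and Vega \cite{KPV}. Two steps of this scheme rely on closeness to a soliton and require new arguments.

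The first one is localization. The momentum is monotone only where $m_3$ is small, and a large solution may focus at unknown places. We construct the limit profiles as the typical points of an invariant measure. (Invariant measures were related to soliton resolution, in a different way, by Chatterjee \cite{Chat}.) The ergodic theorem shows that most of the distant subsonic strips carry little energy. The total momentum which crosses such a strip is a small multiple of $2\pi$, hence zero. A counting argument then shows that $m_3$ is small on \emph{all} the distant strips.

The second one is the Liouville theorem, since there is no soliton about which to linearize. The idea that resonance with the continuous spectrum destroys oscillating bound states goes back at least to \cite{Sigal, Denzler, SW}. Here we create a resonance at infinite frequency, by adding to $V$ a weak singularity at a point of the sphere. A solution which crosses this point transversally emits waves whose amplitude decays like a power of the frequency, and this forbids exponential decay in space. By compactness, the obstruction persists for nearby smooth anisotropies. Therefore, for a generic $V$, a localized solution has rank at most one everywhere, and this forces it to be a travelling wave.

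Section \ref{sec:steps} states the intermediate results and deduces the three theorems from them. These results are proved in Sections \ref{sec:basic} to \ref{sec:liouville}. The appendix contains the existence of solutions.

\section{Main steps for the proofs}
\label{sec:steps}

We call $V$ \emph{admissible} when it is of class $C^{12}$ and satisfies \eqref{easy}. Unless otherwise stated, $V$ is any admissible function. We set $v := m_3$ and $h := 1 - v^2$. The letter $A$ denotes positive constants which may change from line to line. By \eqref{easy}, we have $A^{-1} v^2 \leq V \leq A v^2$ and $|\nabla V| \leq A |v|$. In particular,
\begin{equation}
\label{sobolev}
\sup_{x \geq x_0} v(x)^2 \leq 2 \int_{x_0}^{+\infty} |v \, \partial_x v| \leq A \int_{x_0}^{+\infty} \en.
\end{equation}
The equation is invariant under $x \mapsto -x$, so that each statement about right half-lines has a counterpart for left half-lines.

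\subsection{The moving frame}
\label{sub:frame}

We use the Hasimoto transform in the form given in \cite{CSU}. A frame along $m$ is a vector $f = f_1 + i f_2 \in \C^3$, where $f_1$ is a unit tangent vector at $m$ and $f_2 = f_1 \times m$. A tangent vector $\xi$ is identified with the complex number $\xi \cdot f$, so that $\xi \mapsto \xi \times m$ becomes the multiplication by $i$. We let $g := \nabla V(m) \cdot f$, and we denote by $H$ the Hessian of $V$, seen as an $\R$-linear map of $\C$. Both are functions of $R := (m,f)$.

Let $m$ be a smooth solution, and choose $f$ parallel in $x$. We have
\begin{equation}
\label{frame}
\begin{aligned}
\partial_x m &= \Re (\bar q f), & \quad \partial_x f &= - q m,\\
\partial_t m &= \Re (\bar p f), & \quad \partial_t f &= - p m - i \alpha f,
\end{aligned}
\end{equation}
with $\alpha$ real. The compatibility conditions of this system are
\begin{equation}
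\label{compat}
\partial_t q + i \alpha q = \partial_x p, \qquad \partial_x \alpha = \Im (\bar p q).
\end{equation}
Equation \eqref{LL} gives the value of $p$, and the second condition then gives $\alpha$, up to a function of $t$ which is removed by a rotation of the frame. This leads to
\begin{equation}
\label{palpha}
p = i (\partial_x q - g), \qquad \alpha = V(m) - \tfrac12 |q|^2.
\end{equation}
Since $\partial_x g = Hq$, the first condition becomes
\begin{equation}
\label{NLS}
\boL q = N := \alpha q + H q, \qquad \text{where} \quad \boL := i \partial_t + \partial_{xx}.
\end{equation}

\begin{definition}
A \emph{finite energy solution} is a continuous map $m : \R^2 \to \S^2$ such that $\sup_t E(m(t)) < +\infty$ and $\partial_x m \in L^4_{\rm loc}(\R, L^\infty(\R))$, and which has a continuous frame for which \eqref{frame}, \eqref{palpha} and \eqref{NLS} hold in the sense of distributions.
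\end{definition}

We do not use the uniqueness of these solutions. What we need is their compactness.

\begin{prop}
\label{prop:compact}
$(i)$ Let $m$ be a finite energy solution with $\sup_t E(m(t)) + \| V \|_{C^2} \leq M$. There is a constant $A$, depending only on $M$, such that $\| R \|_{C^{1/4}(\R^2)} \leq A$ and, for all $(x,t) \in \R^2$,
\begin{equation}
\label{apriori}
\| q \|_{L^4([t,t+1], L^\infty)} + \| N \|_{L^2(\R \times [t,t+1])} + \| q \|_{L^2([t,t+1], H^{1/2}(x-2,x+2))} \leq A.
\end{equation}
$(ii)$ Let $V_n \to V$ in $C^{12}$, all these functions being admissible, and let $m_n$ be solutions for $V_n$ with energy at most $M$. Along a subsequence, $(m_n,f_n)$ converges locally uniformly to a solution $(m,f)$ for $V$ with energy at most $M$, and $q_n \to q$ in $L^2_{\rm loc}(\R^2)$.
\end{prop}

Since $v$ is uniformly continuous, and square integrable on $\R \times [-T,T]$, we deduce that
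\begin{equation}
\label{vanish}
v(x,t) \to 0 \quad \text{as } |x| \to +\infty, \text{ locally uniformly in } t.
\end{equation}

\subsection{Localization}

The function $z := e_3 \cdot f$, with $e_3 = (0,0,1)$, has modulus $\sqrt h$. On the set where $|v| < 1$, we write
$$z = \sqrt h \, e^{i \theta}, \qquad w := h^{-1} \Im (\bar z q).$$
The pair $(v,w)$ is the usual hydrodynamical pair, and $vw$ is the momentum density. We will see that $\partial_x \theta = - vw$, and that the limit of $\theta$ as $x \to +\infty$ does not depend on $t$. We make this limit equal to $0$ by a constant rotation of the frame. Then
\begin{equation}
\label{theta}
\theta(x,t) = \int_x^{+\infty} [vw](x',t) \, dx'
\end{equation}
is a continuous determination of $\theta$ to the right of any path beyond which $|v| < 1$. The advantage of $\theta$ over this integral is that it remains defined, modulo $2\pi$, when the solution passes through a pole to the right of $x$.

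Let $0 \leq \sigma < 1$ and $\nu := \sqrt{(1 - \sigma)/2}$. Fix a smooth non-decreasing function $\beta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,+\infty)$. For $L \geq 2$, we set
$$\psi_L(x) := a_L \frac{\beta(L - |x|)}{\cosh(\nu x)},$$
where $a_L$ is chosen so that $\int_\R \psi_L = 1$. We have the following version of the monotonicity formula of \cite{dLG, Bahri1}.

\begin{prop}
\label{prop:mono}
There exist $\delta_\sigma \in (0,1/2]$ and $A > 0$, depending only on $\sigma$ and $V$, with the following property. Let $Y$ be $\sigma$-Lipschitz and $L \geq 2$ be $1$-Lipschitz on an interval of times. Assume that $|v| \leq \delta_\sigma$ in the tube $|x - Y(t)| \leq L(t)$. Given a continuous determination of $\theta$ in this tube, set
$$\Theta(t) := \int_\R \psi_{L(t)}(x - Y(t)) \, \theta(x,t) \, dx.$$
Then $\Theta$ is locally Lipschitz, and
\begin{gather}
\label{mono1}
\Theta' \geq \frac1A \int_{|x - Y| \leq 1} \en - A e^{-\nu L} \int_{|x - Y| \leq L} \en,\\
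\label{mono2}
|\Theta'| \leq A \int_{|x - Y| \leq L} e^{-\nu |x - Y|} \en,\\
\label{mono3}
\dist (\Theta, 2 \pi \Z) \leq A \int_{Y - L}^{+\infty} \en.
\end{gather}
\end{prop}

The next statement is our substitute for orbital stability. It turns smallness on average into uniform smallness.

\begin{prop}
\label{prop:small}
Let $m$ be a finite energy solution, and let $Y : \R \to \R$ be $\sigma$-Lipschitz, with $\sigma < 1$. Set
$$\boE_j := \int_\R \int_j^{j+1} \en(x + Y(t), t) \, dx \, dt.$$
Assume that, for both signs,
\begin{equation}
\label{hyp:small}
\liminf_{t \to \pm \infty} \int_{Y(t)}^{+\infty} \en(x,t) \, dx = 0, \qquad \text{and that} \quad \lim_{D \to +\infty} \frac1D \sum_{j=0}^{D-1} \boE_j = 0.
\end{equation}
Then, for any $\delta > 0$, there is a number $r$ such that $|v(x,t)| \leq \delta$ for all $t \in \R$ and all $x \geq Y(t) + r$.
\end{prop}

We say that a finite energy solution is \emph{localized} if there is $\mu > 0$ such that
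$$\int_{-T}^T \int_\R \en \, e^{2 \mu |x|} \, dx \, dt < +\infty,$$
for all $T > 0$. No uniformity with respect to $T$ is required.

\begin{prop}
\label{prop:local}
Let $m$ be a finite energy solution and $0 \leq \sigma < 1$. Assume that
$$\liminf_{t \to \pm \infty} \int_{|x| \geq \sigma |t|} \en(x,t) \, dx = 0,$$
and that for any $\delta > 0$ there is $r_0 > 0$ such that $|v| \leq \delta$ for $|x| \geq r_0 + \sigma |t|$. Then $m$ is localized.
\end{prop}

\subsection{Smoothness and rigidity of localized solutions}

Given $\mu > 0$ and a bounded open interval $I$, we denote by $\boX$ the space of functions $u$ such that $e^{\mu |x|} u \in L^2(\R \times I')$ for any compact interval $I' \subset I$. We set $U := (R, q, p)$.

\begin{prop}
\label{prop:smooth}
Let $m$ be a finite energy solution such that
$$\sup_t E(m(t)) + \| V \|_{C^{12}} + \int_I \int_\R \en \, e^{2 \mu |x|} \, dx \, dt \leq M.$$
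Then $U$ and its space-time derivatives of order at most $4$ are bounded on $\R \times I'$ by a constant depending only on $M$, $\mu$, $I$ and $I'$. Moreover, $p$ and the derivatives of $U$ of orders $1$ to $4$ belong to $\boX$.
\end{prop}

We now introduce the singular anisotropies. Let $W \in \boV$, let $a \in \S^2$ lie outside the equator, and let $\boG a$ be its orbit. Let $\chi \geq 0$ be a smooth cut-off function, equal to $1$ near $0$. We take its support so small that the functions $\chi(|m - b|)$, for $b \in \boG a$, have disjoint supports which avoid the equator. For $\eps > 0$ and an odd integer $n \geq 13$, we set
\begin{equation}
\label{singular}
W_\eps(m) := W(m) + \eps \sum_{b \in \boG a} \chi(|m - b|) \, |m \times b|^n.
\end{equation}
This function is of class $C^{n-1}$, and is admissible.

\begin{prop}
\label{prop:singular}
Let $m$ be a finite energy solution for $V = W_\eps$, such that $\en \, e^{2 \mu |x|}$ is integrable on $\R \times (-2,2)$ for some $\mu > 0$. If $m(\cdot, 0)$ meets $\boG a$, then there is a point $x$ such that
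$$m(x,0) \in \boG a \quad \text{and} \quad [\partial_x m \times \partial_t m](x,0) = 0.$$
\end{prop}

From this proposition, we derive the Liouville theorem which defines the set $\boV_*$.

\begin{thm}
\label{thm:liouville}
There exists a dense $G_\delta$ subset $\boV_*$ of $\boV$ such that, for $V \in \boV_*$, any localized solution is a constant or a soliton.
\end{thm}

\subsection{Proof of Theorem \ref{thm:main}}

\setcounter{step}{0}
\begin{step}
Construction of an invariant measure.
\end{step}

Fix $M > 0$. Let $\Omega$ be the set of triples $\omega = (m,f,y)$, where $(m,f)$ is a solution with energy at most $M$, and $y$ is $\sigma$-Lipschitz with $y(0) = 0$. By Proposition \ref{prop:compact}, it is a compact metrizable space for the locally uniform convergence. It carries the continuous flow
$$S_s \omega := \big( R(\cdot + y(s), \cdot + s), \ y(\cdot + s) - y(s) \big).$$
The bounded function
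$$\boD(\omega) := \int_0^1 d \big( m(\cdot + y(t), t), \boS_\sigma \big) \, dt$$
is continuous on $\Omega$. Indeed, if $\omega_n \to \omega$, then $m_n(t) \to m(t)$ in $H^1_{\rm loc}(\R)$ for almost every $t$, along a subsequence.

Suppose that the theorem is false for the bound $M$. Then there are $\omega_n \in \Omega$ and $T_n \to +\infty$ for which the averages in \eqref{eq:main} stay away from $0$. A weak limit $\mathbb P$ of the measures $T_n^{-1} \int_0^{T_n} \delta_{S_s \omega_n} \, ds$ is an invariant probability measure such that $\mathbb E \, \boD > 0$. We obtain a contradiction by showing that $m$ is almost surely a constant or a soliton with speed $|c| \leq \sigma$.

\begin{step}
Let $0 < \eps < 1 - \sigma$. Almost surely, \eqref{hyp:small} holds for $Y(t) := y(t) + \eps |t|$.
\end{step}

Set $\rho(x,t) := \en(x + y(t), t)$. By invariance, the measure $\lambda(B) := \mathbb E \int_B \rho(x,t) \, dx$ does not depend on $t$, and its mass is at most $M$. Hence the expectation of $\int_{|x| \geq \eps |t|} \rho(x,t) \, dx$ tends to $0$ as $t \to \pm \infty$. By the Fatou lemma, we have almost surely
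\begin{equation}
\label{liminf}
\liminf_{t \to \pm \infty} \int_{|x| \geq \eps |t|} \rho(x,t) \, dx = 0.
\end{equation}
This gives the first condition. For the second one, we introduce, for $r \geq 0$,
$$Z_r(\omega) := \iint_{x \geq r, \ 0 \leq x - \eps t \leq 1} \rho(x,t) \, dx \, dt.$$
Its expectation is $\eps^{-1} \lambda([r,+\infty))$. Let $\boE_j^+$ be the contribution of the positive times to $\boE_j$. For $j \geq r$, a translation in time gives
$$\boE_j^+(\omega) = \iint_{t \geq 0, \ j \leq x - \eps t \leq j+1} \rho(x,t) \, dx \, dt \leq Z_r(S_{-j/\eps} \, \omega).$$
Taking $r = 0$, we see that each $\boE_j^+$ is almost surely finite. The Birkhoff ergodic theorem for the map $S_{-1/\eps}$ then yields
$$\mathbb E \Big[ \limsup_{D \to +\infty} \frac1D \sum_{j=0}^{D-1} \boE_j^+ \Big] \leq \mathbb E Z_r,$$
for any $r$. The right-hand side tends to $0$ as $r \to +\infty$. The negative times are handled in the same way.

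\begin{step}
End of the proof.
\end{step}

We apply Proposition \ref{prop:small} and its counterpart on the left. In view of \eqref{liminf}, the assumptions of Proposition \ref{prop:local} hold almost surely, with $\sigma + \eps$ instead of $\sigma$. Thus $m$ is localized, and it is a constant or a soliton by Theorem \ref{thm:liouville}. In the latter case, \eqref{liminf} forces $|c| \leq \sigma + \eps$. We conclude by letting $\eps \to 0$ along a sequence. \qed

\subsection{Proofs of Theorems \ref{thm:rigid} and \ref{thm:alltimes}}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The smallness of $v$ required in Proposition \ref{prop:local} follows from \eqref{sobolev} for large $|t|$, and from \eqref{vanish} for bounded $|t|$. Hence $m$ is localized, and Theorem \ref{thm:liouville} applies. A soliton with speed $|c| > \sigma$ does not satisfy the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alltimes}]
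Let $\eps := (1 - \sigma)/2$ and $\delta := \delta_{\sigma + \eps}$. We use Proposition \ref{prop:mono} for the speed $\sigma + \eps$. With $\theta$ given by \eqref{theta}, we set
$$P(t,L) := \int_\R \psi_L(x - y(t) - r_0 - L) \, \theta(x,t) \, dx,$$
for $t \geq 0$ and $L \geq 2$. This function is bounded. If $L(\cdot) \geq 2$ is $\eps$-Lipschitz, then \eqref{mono1} gives
\begin{equation}
\label{monoP}
\frac{d}{dt} P(t,L(t)) \geq \frac1A \int_{|x - y(t) - r_0 - L(t)| \leq 1} \en - A e^{-\nu L(t)}.
\end{equation}

We claim that $P(t,L)$ has a limit as $L \to +\infty$ with $L \leq \eps t/2$. Indeed, let $t_2 \geq 2 t_1$ and $L_1 \leq L_2 \leq \eps t_2/2$. The function
$$L(t) := \min \big\{ L_1 + \eps (t - t_1), \ L_2 + \eps (t_2 - t) \big\}$$
joins $(t_1,L_1)$ to $(t_2,L_2)$, so that $P(t_2,L_2) \geq P(t_1,L_1) - A e^{-\nu L_1}$ by \eqref{monoP}. The lower limit is therefore at least the upper limit.

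Along a subsequence, $m(\cdot + y(t_n), \cdot + t_n)$ converges to a solution $m^*$ as in Proposition \ref{prop:compact}, and $y(\cdot + t_n) - y(t_n)$ converges to a path $y^*$. Given $r \geq 2$, we integrate \eqref{monoP} on $[t_n - T, t_n + T]$ with $L(t) = r + \eps |t - t_n|$. We let $n \to +\infty$ and then $T \to +\infty$. By the claim, the boundary terms cancel in the limit, and the energy density of $m^*$ satisfies
$$\int_\R \int_{|x - y^*(t) - r_0 - r - \eps |t|| \leq 1} \en^* \, dx \, dt \leq A e^{-\nu r}.$$
The same holds on the left. Hence $m^*$ is localized, and Theorem \ref{thm:liouville} applies.
\end{proof}

\section{Proofs of compactness and monotonicity}
\label{sec:basic}

\subsection{Proof of Proposition \ref{prop:compact}}

We rely on the Strichartz and Kato estimates (see \cite{LP})
$$\| e^{it\partial_{xx}} u \|_{L^4_t L^\infty_x} + \| |\partial_x|^{1/2} e^{it\partial_{xx}} u \|_{L^\infty_x L^2_t} \leq A \| u \|_{L^2}.$$
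Since $\| q(t) \|_{L^2} \leq A$, we have $\| N(t) \|_{L^2} \leq A (1 + \| q(t) \|_{L^\infty}^2)$. Thus $q \in C(\R, L^2)$, and the Duhamel formula holds. On an interval $J$ of length at most $1$, it gives
$$\| q \|_{L^4(J, L^\infty)} \leq A + A |J|^{1/2} \| q \|_{L^4(J,L^\infty)}^2.$$
A continuity argument on short intervals bounds the first term in \eqref{apriori}. The bound on the second term follows, and the bound on the third one is then a consequence of the Kato estimate.

By \eqref{frame}, $\partial_x R$ is bounded in $L^2$, and $\partial_t R$ is bounded in $H^{-1} + L^\infty$, uniformly in time. The regularization of $R$ in $x$ at scale $r \leq 1$ is thus $A r^{1/2}$-close to $R$, and its time derivative is at most $A r^{-3/2}$. Choosing $r = |t - t'|^{1/2}$ proves the H\"older bound.

In $(ii)$, the convergence of the frames follows from the Ascoli theorem. The functions $q_n$ are bounded in $L^2_{\rm loc} H^{1/2}_{\rm loc}$, and $\partial_t q_n$ is bounded in $L^2_{\rm loc} H^{-2}$. By the Aubin-Lions lemma, a subsequence converges in $L^2_{\rm loc}(\R^2)$. It also converges in $L^3_{\rm loc}(\R^2)$, being bounded in $L^6_{\rm loc}(\R^2)$. This is enough to take the limit in \eqref{frame} and \eqref{NLS}, once the products $R \, \partial_x q$ are written as $\partial_x (R q) - q \, \partial_x R$. The bounds pass to the limit by lower semi-continuity. \qed

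\subsection{Proof of Proposition \ref{prop:mono}}

From \eqref{frame}, we have
$$\partial_x z = - vq, \qquad \partial_t z = - vp - i \alpha z, \qquad \bar z q = \partial_x v + i h w.$$
Consequently, $\Im (\bar z p) = \Re ( \bar z (\partial_x q - g) ) = \partial_{xx} v + v |q|^2 - e_3 \cdot \nabla V$. We insert these identities in $h \, d\theta = \Im (\bar z \, dz)$, and use the formula
$$- \frac{v \, \partial_{xx} v}{h} = \frac12 \partial_{xx} \ln h + \frac{1 + v^2}{h^2} (\partial_x v)^2.$$
On the open set where $|v| < 1$, we obtain
\begin{equation}
\label{stream}
\partial_x \theta = - vw, \qquad \partial_t \theta = Q + \tfrac12 \partial_{xx} \ln h,
\end{equation}
with
$$Q := \frac{3 - v^2}{2 h^2} (\partial_x v)^2 + \frac{1 - 3v^2}{2} w^2 + \frac vh \, e_3 \cdot \nabla V - V.$$
These computations involve only products of $H^1_{\rm loc}$ functions by $H^{-1}_{\rm loc}$ distributions, and are valid for finite energy solutions. By \eqref{easy}, the last two terms of $Q$ add up to $v^2/2 + O(|v|^3)$. Hence, for $|v| \leq 1/2$,
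\begin{equation}
\label{pointwise}
(1 - A|v|) \, \en \leq Q \leq A \en, \qquad \max \big\{ |vw|, \tfrac12 |\ln h| \big\} \leq (1 + A|v|) \, \en.
\end{equation}

Let $\Phi_L(x) := \int_{-\infty}^x \psi_L$. The functions $\psi_L$ and $\partial_L \Phi_L$ are supported in $[-L,L]$, and
$$|\psi_L''| \leq \nu^2 \psi_L + A e^{-\nu L}, \qquad |\partial_L \Phi_L| \leq A e^{-\nu L}.$$
We differentiate $\Theta$ and integrate by parts. With all the weights evaluated at $x - Y$, equations \eqref{stream} give
$$\Theta' = \int_\R \psi_L \, (Q - Y' vw) + \frac12 \int_\R \psi_L'' \ln h + L' \int_\R \partial_L \Phi_L \, vw.$$
This proves \eqref{mono2}. By \eqref{pointwise}, we also have
$$Q - \sigma |vw| - \tfrac12 \nu^2 |\ln h| \geq \big( 1 - \sigma - \nu^2 - A \delta_\sigma \big) \en \geq \frac{1 - \sigma}{4} \, \en,$$
when $\delta_\sigma$ is small enough. This proves \eqref{mono1}.

We next justify the normalization of $\theta$. On a compact interval of times, $|v| \leq \delta_\sigma$ for $x$ large by \eqref{vanish}. Since $vw$ is integrable there, a continuous determination of $\theta$ has a limit $\theta_+(t)$ as $x \to +\infty$. We integrate \eqref{mono2} in time, with $L = 2$ and a constant $Y$ tending to $+\infty$. This shows that $\theta_+$ is constant, and \eqref{theta} follows.

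Finally, \eqref{mono3} is obvious unless its right-hand side is small. In that case, $|v| \leq 1/2$ on $[Y - L, +\infty)$ by \eqref{sobolev}. Formula \eqref{theta} then holds there modulo $2\pi$, and we conclude by \eqref{pointwise}. \qed

\section{Proofs of localization and smoothness}

\subsection{Proof of Proposition \ref{prop:small}}

We may assume that $\delta \leq \delta_\sigma$. In this proof, the constants depend only on $\delta$, $\sigma$, $V$ and the energy of $m$. We call an integer $j$ \emph{occupied} if the strip
$$\big\{ (x,t) \in \R^2 : j \leq x - Y(t) \leq j+1 \big\}$$
contains a point at which $|v| > \delta$. By the H\"older bound of Proposition \ref{prop:compact}, we then have
\begin{equation}
\label{occupied}
\boE_j \geq A^{-1}.
\end{equation}
We must show that the large integers are not occupied. We first show that an occupied strip cannot be enclosed cheaply between two strips with very little energy.

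\setcounter{step}{0}
\begin{step}
\label{step:trap}
Let $j < k$ be such that $\boE_j \leq \gamma$ and $\boE_k \leq \gamma$. If some integer strictly between $j$ and $k$ is occupied, then
$$\Sigma := \sum_{l=j}^k (1 + \boE_l) \geq A^{-1} \gamma^{-1/6}.$$
\end{step}

We can suppose that $\gamma \leq 1/9$. Let $\Pi$ be the convolution in $x$ by an even non-negative mollifier at scale $\gamma^{1/2}$, supported in $[-\gamma^{1/2}, \gamma^{1/2}]$. Let $\phi = \phi_0(x - Y(t))$, where $0 \leq \phi_0 \leq 1$ is equal to $1$ on $[j + \frac23, k + \frac13]$, is supported in $[j + \frac13, k + \frac23]$, and satisfies $|\phi_0'| \leq A$. We consider the low frequency energy
$$F(t) := \int_\R \phi \, \big( \tfrac12 |\Pi q|^2 + V(m) \big) \, dx.$$
Since $\Im (\bar q N) = \Im (\bar q \, \partial_x g)$, we have
\begin{align*}
\partial_t \big( \tfrac12 |\Pi q|^2 \big) &= - \partial_x \Im \big( \overline{\Pi q} \, \partial_x \Pi q \big) + \Im \big( \overline{\Pi q} \, \Pi N \big),\\
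\partial_t V(m) &= - \partial_x \Im (\bar g q) - \Im (\bar q N).
\end{align*}
Therefore,
\begin{align*}
F' = {} & \int_\R \partial_x \phi \, \Big[ \Im \big( \overline{\Pi q} \, \partial_x \Pi q + \bar g q \big) - Y' \big( \tfrac12 |\Pi q|^2 + V \big) \Big]\\
& + \Im \int_\R \overline{\big( \Pi (\phi \, \Pi q) - \phi q \big)} \, N.
\end{align*}
The first term involves only the strips $j$ and $k$. Its $L^1(\R)$ norm is at most $A \gamma^{-1/2} (\boE_j + \boE_k) \leq A \gamma^{1/2}$. By the $H^{1/2}$ bound in \eqref{apriori}, the $L^2$ norm of $\Pi (\phi \Pi q) - \phi q$ on a unit square is at most $A \gamma^{1/4}$. During a unit interval of times, the support of this function is covered by $A \Sigma$ such squares. Using the bound on $N$ in \eqref{apriori}, we get
\begin{equation}
\label{almost}
|F(t) - F(t_1)| \leq A \gamma^{1/2} + A \gamma^{1/4} \Sigma^{1/2} (1 + |t - t_1|),
\end{equation}
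for all $t$ and $t_1$.

As there is an occupied integer between $j$ and $k$, the H\"older bound provides a constant $\kappa > 0$ and a time $t_1$ such that $F(t_1) \geq 2 \kappa$. On the other hand, $\int_\R F \leq \Sigma$, so that $F(t) \leq \kappa$ for some $t \in [t_1, t_1 + \Sigma/\kappa]$. Since $\Sigma \geq 1$, inequality \eqref{almost} gives $\kappa \leq A \gamma^{1/4} \Sigma^{3/2}$. This proves Step \ref{step:trap}.

Now let $D$ be a large integer. The non-occupied integers in $\{ 0, \ldots, D-1 \}$ split into maximal runs of consecutive integers, which we call \emph{gaps}. We call a gap with $\ell$ elements \emph{clean} if $\ell \geq \ell_0$ and if the sum of the $\boE_j$ over this gap is at most $\eta \ell$. The numbers $\eta > 0$ and $\ell_0 \geq 8$ are fixed below, independently of $D$.

\begin{step}
\label{step:clean}
For $\eta$ small and $\ell_0$ large, a clean gap with $\ell$ elements contains an integer $j$ such that $\boE_j \leq e^{-\nu \ell/5}$.
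\end{step}

Let $L := \ell/4$. There are at least $\ell/3$ integers $j$ for which the tube $|x - Y(t) - j| \leq L$ lies in the union of the strips of the gap. Let $\Theta_j$ be the function of Proposition \ref{prop:mono} for this tube. By \eqref{mono2},
$$\int_\R |\Theta_j'| \leq A \sum_k e^{-\nu |j - k|} \boE_k,$$
where $k$ runs over the gap. The sum over $j$ of the right-hand sides is at most $A \eta \ell$. Hence, if $\eta$ is small enough, one of these integers satisfies $\int_\R |\Theta_j'| < 2\pi$.

This function $\Theta_j$ has limits at $\pm \infty$. They belong to $2 \pi \Z$ by \eqref{mono3} and the first condition in \eqref{hyp:small}, so that they are equal. We integrate \eqref{mono1} over $\R$ and obtain
$$\boE_j \leq A \eta \ell \, e^{-\nu \ell/4} \leq e^{-\nu \ell/5},$$
when $\ell_0$ is large enough.

\begin{step}
For $D$ large enough, there is a gap with more than $D/2$ elements.
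\end{step}

By \eqref{occupied} and the second condition in \eqref{hyp:small}, the number of occupied integers is $o(D)$, and so is the number of gaps. The gaps with fewer than $\ell_0$ elements thus have a total length $o(D)$. The other gaps which are not clean have a total length at most $\eta^{-1} \sum_{j < D} \boE_j = o(D)$. Hence the clean gaps have a total length $D - o(D)$.

Let $n(\ell)$ be the number of clean gaps with at least $\ell$ elements. For $\ell \geq \ell_0$, we pick in each of them the integer given by Step \ref{step:clean}. Two consecutive such integers are separated by an occupied one. By Step \ref{step:trap},
$$\big( n(\ell) - 1 \big) A^{-1} e^{\nu \ell/30} \leq 2 \sum_{j < D} (1 + \boE_j) \leq 4D,$$
for $D$ large. If we leave out a longest clean gap, the total length of the other ones is therefore
$$\sum_{\ell \geq 1} \big( n(\ell) - 1 \big)_+ \leq A D \Big( \ell_0 e^{-\nu \ell_0/30} + \sum_{\ell > \ell_0} e^{-\nu \ell/30} \Big) \leq \frac D4,$$
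provided that $\ell_0$ is large enough. The longest clean gap has at least $3D/4 - o(D)$ elements, which proves this step.

Finally, if $j$ is occupied and $D = 2j$, then no gap has more than $D/2$ elements. This is impossible for $j$ large. \qed

\subsection{Proof of Proposition \ref{prop:local}}

Let $\eps := (1 - \sigma)/2$, and take the number $r_0$ which corresponds to $\delta_{\sigma + \eps}$. For $r \geq 2$, we apply Proposition \ref{prop:mono} with the speed $\sigma + \eps$, the determination \eqref{theta}, and
$$L(t) := r + \eps |t|, \qquad Y(t) := r_0 + \sigma |t| + L(t).$$
We have $|\Theta(t)| \leq A \int_{\sigma |t|}^{+\infty} \en$, so that $\Theta$ tends to $0$ along two sequences of times going to $+\infty$ and $-\infty$. Integrating \eqref{mono1} between these times gives
$$\int_\R \int_{|x - Y(t)| \leq 1} \en \, dx \, dt \leq A \int_\R e^{-\nu L(t)} \, dt \leq A e^{-\nu r}.$$
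We multiply by $e^{\nu r/2}$, sum over the integers $r$, and argue similarly on the left. This shows that $m$ is localized, with $\mu = \nu/4$. \qed

\subsection{Proof of Proposition \ref{prop:smooth}}

We start with a linear lemma, whose first inequality is a form of the estimate of \cite{KPV}. We denote by $\widetilde u(\xi,\tau) := \iint e^{-i(x\xi + t\tau)} u \, dx \, dt$ the space-time Fourier transform.

\begin{lem}
\label{lem:linear}
Let $\lambda \in \R \setminus \{ 0 \}$, and let $u$ have compact support in time, with $e^{\lambda x} u \in L^2(\R^2)$. Then
\begin{align}
\label{lin1}
\| e^{\lambda x} u \|_{L^\infty_t L^2_x} & \leq \| e^{\lambda x} \boL u \|_{L^1_t L^2_x},\\
\label{lin2}
\| \partial_x (e^{\lambda x} u) \|_{L^2(\R^2)} & \leq A_\lambda \| e^{\lambda x} \boL u \|_{L^2(\R^2) + L^1_x L^2_t}.
\end{align}
\end{lem}

\begin{proof}
Set $\phi := e^{\lambda x} u$ and $F := e^{\lambda x} \boL u$. Their Fourier transforms in $x$ satisfy
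$$\partial_t \widehat \phi = \big( 2 \lambda \xi + i (\lambda^2 - \xi^2) \big) \widehat \phi - i \widehat F.$$
We integrate this equation from $+\infty$ when $\lambda \xi > 0$, and from $-\infty$ otherwise. This gives $|\widehat \phi(\xi,t)| \leq \int_\R |\widehat F(\xi,s)| \, ds$, whence \eqref{lin1}. We also have
$$|\xi \, \widetilde \phi|^2 = \frac{|\widetilde F|^2}{(\xi + b/\xi)^2 + 4 \lambda^2}, \qquad b := \tau - \lambda^2.$$
The multiplier is bounded, which settles the case of $F \in L^2$. Its integral in $\xi$ is bounded independently of $b$, because $|\xi + b/\xi| \geq \big| |\xi| - \max \{ -b, 0 \}^{1/2} \big|$. Since $\| \sup_\xi |\widetilde F| \|_{L^2_\tau} \leq A \| F \|_{L^1_x L^2_t}$, inequality \eqref{lin2} follows.
\end{proof}

We turn to Proposition \ref{prop:smooth}. All the bounds below are local in $t \in I$. We know that $q \in \boX$. We prove by induction on $0 \leq k \leq 10$ that
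\begin{equation}
\label{induction}
e^{\mu |x|} \partial_x^k q \in L^\infty_t L^2_x \quad \text{and} \quad \partial_x^{k+1} q \in \boX.
\end{equation}
Assume that this holds for the integers less than $k$. The function $\partial_x^k N$ is a sum of products of a bounded function of $R$ by one or more factors $\partial_x^j q$, with total order at most $k$. We claim that
\begin{equation}
\label{tame}
\| e^{\mu |x|} \partial_x^k N \|_{L^2_x} \leq A \big( 1 + \| q \|_{L^\infty_x}^2 \big) \sum_{j \leq k} \| e^{\mu |x|} \partial_x^j q \|_{L^2_x}.
\end{equation}
For $k \leq 1$, this is a pointwise inequality. For $k \geq 2$, the factors of order at most $k - 2$ are bounded by the induction hypothesis. Each product has at most one factor of higher order, except for the terms of size $|\partial_x q|^2$ when $k = 2$. These are controlled by $\| e^{\mu |x|} \partial_x q \|_{L^2} \| \partial_x q \|_{L^\infty} \leq A \| \partial_x q \|_{H^1}$. This proves \eqref{tame}.

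By \eqref{apriori}, the right-hand side of \eqref{tame} is in $L^1_t$. We apply \eqref{lin1} to $\eta(t) \partial_x^k q$, with $\eta \in C_c^\infty(I)$ and $\lambda = \pm \mu$, and obtain the first half of \eqref{induction}. The right-hand side of \eqref{tame} is now in $L^2_t$, and \eqref{lin2} gives the second half.

In particular, the functions $\partial_x^j q$ are bounded and belong to $\boX$ for $j \leq 9$. By \eqref{frame}, \eqref{palpha} and \eqref{NLS}, the function $p$ and the derivatives of $U$ of orders $1$ to $4$ are polynomials in these functions and their conjugates. The coefficients are bounded functions of $R$. The constant term is $O(|v|)$, since $V$ and $g$ vanish on the equator. As $v \in \boX$, the proposition follows. \qed

\section{Proof of the Liouville theorem}
\label{sec:liouville}

\subsection{Proof of Proposition \ref{prop:singular}}

We argue by contradiction, and write $X = (x,t)$. By Proposition \ref{prop:smooth}, the map $U$ is of class $C^3$. We assume that $\partial_x m \times \partial_t m \neq 0$ at each point $(x,0)$ where $m \in \boG a$. By \eqref{vanish} and the inverse function theorem, there are finitely many such points $X_j = (x_j,0)$. We fix an interval $I$ around $0$, so small that
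\begin{equation}
\label{transverse}
\dist (m(X), \boG a) \geq A^{-1} \min \big\{ 1, \min_j |X - X_j| \big\} \quad \text{on } \R \times I.
\end{equation}
The space $\boX$ now refers to this interval, and boundedness is understood locally in time. Let $\boY$ be the space of functions dominated by a multiple of
$$\sum_j |X - X_j|^{-1} \mathbf 1_{|X - X_j| \leq 1}.$$
They need not be square integrable, but they belong to $L^1_x L^2_t$. Lemma \ref{lem:linear} therefore shows that
\begin{equation}
\label{gain}
u \in \boX \quad \text{and} \quad \boL u \in \boX + \boY \quad \Longrightarrow \quad \partial_x u \in \boX.
\end{equation}
The derivatives below are computed away from the points $X_j$. Since they are integrable near these points, they are also the distributional derivatives on $\R \times I$.

\setcounter{step}{0}
\begin{step}
The equation for $p$.
\end{step}

We differentiate $p = i(\partial_x q - g)$ in time, and use \eqref{compat} together with $\partial_t g + i \alpha g = Hp$. This gives
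\begin{equation}
\label{eq:p}
\boL p = \boF(U) := \alpha p + i \Im (\bar p q) \, q + Hp.
\end{equation}
Let $K(\zeta)$ be the Euclidean Hessian of $\zeta \mapsto |\zeta|^n$ on $\C = \R^2$. It is homogeneous of degree $n - 2$. For $b \in \boG a$, set $\zeta_b := - b \cdot f$. This is a linear function of $U$, with $|\zeta_b| = |m \times b|$. By \eqref{frame},
\begin{equation}
\label{zeta}
\partial_x \zeta_b = (m \cdot b) \, q, \qquad \partial_t \zeta_b + i \alpha \zeta_b = (m \cdot b) \, p.
\end{equation}
In the frame, the gradient of $|m \times b|^n$ is $n (m \cdot b) |\zeta_b|^{n-2} \zeta_b$, and its Hessian is
$$\big( 1 - |\zeta_b|^2 \big) K(\zeta_b) - n |\zeta_b|^{n-2} \, \zeta_b \otimes \zeta_b.$$
This differs from $K(\zeta_b)$ by a homogeneous function of degree $n$. Hence
\begin{equation}
\label{split}
\boF(U) = \eps \sum_{b \in \boG a} \chi(|m - b|) \, K(\zeta_b) p + \boF_0(U),
\end{equation}
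where the derivatives of $\boF_0$ of order at most $n$ are locally bounded. In particular, along the solution,
\begin{equation}
\label{symbol}
|D^l \boF(U)| \leq A \big( 1 + \dist (m, \boG a)^{n-2-l} \big), \qquad 0 \leq l \leq n.
\end{equation}

\begin{step}
\label{step:time}
The following statement holds for $k = n - 1$:
\begin{equation}
\label{Hk}
\partial_t^s U \in \boX \ \text{ for } 1 \leq s \leq k, \qquad \partial_x \partial_t^s U \in \boX \ \text{ for } 0 \leq s \leq k.
\end{equation}
\end{step}

It holds for $k = 3$ by Proposition \ref{prop:smooth}. Assume it for some $k \geq 3$. A function $u$ is bounded when $u$, $\partial_x u$, $\partial_t u$ and $\partial_x \partial_t u$ are square integrable. Thus $\partial_t^s U$ is bounded for $s \leq k - 1$, and we already know that $\partial_x U$ is bounded. This has the following consequence.

\begin{quote}
$(\ast)$ The products of derivatives of $U$ which arise when $\partial_t^k$ or $\partial_x \partial_t^k$ is applied to a function of $U$ belong to $\boX$. The same is true for $\partial_t^{k+1}$, provided that $\partial_t^{k+1} U \in \boX$.
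\end{quote}
Indeed, in each such product, one factor is in $\boX$ and all the other ones are bounded.

Now let $k \leq n - 2$. By \eqref{symbol}, the coefficients $D^l \boF(U)$ are bounded for $l \leq n - 2$. In a derivative of $\boF(U)$ of order $n - 1$, the coefficient $D^{n-1} \boF(U)$ is multiplied only by first derivatives of $U$, which are bounded. In view of \eqref{transverse} and $(\ast)$, we deduce that
$$\partial_t^k \boF(U) \in \boX, \qquad \partial_x \partial_t^k \boF(U) \in \boX + \boY.$$
By \eqref{gain}, we have $\partial_{xx} \partial_t^k p \in \boX$, and \eqref{eq:p} then gives $\partial_t^{k+1} p \in \boX$. We also have $\partial_t^{k+1} (R,q) \in \boX$, by \eqref{frame}, \eqref{compat} and $(\ast)$. Thus $\partial_t^{k+1} U \in \boX$.

We can now use the second part of $(\ast)$. It gives $\partial_t^{k+1} \boF(U) \in \boX + \boY$, so that $\partial_x \partial_t^{k+1} p \in \boX$ by \eqref{gain}. Finally, $\partial_x R$ and $\partial_x q = g - ip$ are functions of $U$ with bounded derivatives up to the order $n - 1 \geq k + 1$. Hence $\partial_x \partial_t^{k+1} (R,q) \in \boX$ by $(\ast)$. This proves \eqref{Hk} for $k+1$.

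\begin{step}
\label{step:rest}
Extraction of the leading singularity.
\end{step}

Let $q_j := q(X_j)$ and $p_j := p(X_j)$. By assumption, the linear map $\Lambda_j (x,t) := x q_j + t p_j$ is invertible from $\R^2$ to $\C$. We set $K_j(X) := K(\Lambda_j X) p_j$. Let $\eta \in C_c^\infty(I)$ and $\phi \in C_c^\infty(\R \times I)$ be equal to $1$ near the origin. We define a function $r$, with compact support in time, by
\begin{equation}
\label{def:r}
\boL (\eta p) = \eta \boF(U) + i \eta' p = \eps \sum_j [\phi K_j](X - X_j) + r.
\end{equation}
We claim that
\begin{equation}
\label{rest}
\partial_x \partial_t^{n-1} r \in L^1_x L^2_t.
\end{equation}

It is enough to show that this function belongs to $\boX + \boY$. Outside a neighbourhood of the points $X_j$, it is in $\boX$ by Step \ref{step:time} and $(\ast)$. Near $X_j$, we expand $\partial_x \partial_t^{n-1} \boF(U)$ by the chain rule. The terms which contain $D^l \boF$ with $l \leq n-2$ are in $\boX$. Those with $l = n - 1$ involve only derivatives of $U$ of order at most $2$, and are in $\boY$. By \eqref{split}, the only term with $l = n$ is equal, modulo $\boY$, to
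$$\eps \, D^n K(\zeta) [\partial_x \zeta, \partial_t \zeta, \ldots, \partial_t \zeta] \, p,$$
where $\zeta := \zeta_b$ and $b := m(X_j)$. By \eqref{zeta}, we have
$$\zeta(X) = \Lambda_j (X - X_j) + O(|X - X_j|^2), \qquad (\partial_x \zeta, \partial_t \zeta, p) = (q_j, p_j, p_j) + O(|X - X_j|).$$
Since $D^n K$ is homogeneous of degree $-2$, this term is equal to
$$\eps \, [\partial_x \partial_t^{n-1} K_j](X - X_j) + O(|X - X_j|^{-1}).$$
This proves \eqref{rest}.

\begin{step}
Restriction to the parabola.
\end{step}

The functions $\eta p$ and $\boL(\eta p)$ are integrable on $\R^2$. Hence the Fourier transform of $\boL (\eta p)$ vanishes on the parabola $\tau = - \xi^2$. By \eqref{def:r},
\begin{equation}
\label{parabola}
\widetilde r(\xi, -\xi^2) = - \eps \sum_j e^{-i x_j \xi} \, \widetilde{\phi K_j}(\xi, -\xi^2).
\end{equation}

Away from the origin, the Fourier transform of $|\zeta|^n$ on $\R^2$ is $\gamma_n |\omega|^{-n-2}$, with
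$$\gamma_n = 2^{n+2} \pi \, \frac{\Gamma(n/2 + 1)}{\Gamma(-n/2)}.$$
This constant is not zero, since $n$ is odd. The function $K_j$ is the time derivative of $(\nabla |\cdot|^n) \circ \Lambda_j$. Hence, away from the origin,
$$\widetilde K_j(\xi,\tau) = - \frac{\gamma_n}{|\det \Lambda_j|} \, \frac{\tau \, \omega}{|\omega|^{n+2}}, \qquad \omega := (\Lambda_j^{\rm T})^{-1} (\xi,\tau) \in \C.$$
This function is smooth and homogeneous of degree $-n$, and $c_j := \widetilde K_j(0,-1) \neq 0$. Moreover, the Fourier transform of $(1 - \phi) K_j$ decays rapidly at infinity, because the derivatives of high order of this function are integrable. Thus \eqref{parabola} yields, for $\xi \geq 1$,
\begin{equation}
\label{signal}
\widetilde r(\xi,-\xi^2) = - \frac{\eps}{\xi^{2n}} \Big( \sum_j c_j e^{-i x_j \xi} + O \Big( \frac1\xi \Big) \Big).
\end{equation}

On the other hand, the Minkowski inequality and the Plancherel identity in time show that
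$$\int_0^{+\infty} |\widetilde F(\xi,-\xi^2)|^2 \, \xi \, d\xi \leq A \| F \|_{L^1_x L^2_t}^2.$$
We apply this to $F = \partial_x \partial_t^{n-1} r$. By \eqref{rest} and \eqref{signal}, we obtain
$$\int_1^{+\infty} \Big| \sum_j c_j e^{-i x_j \xi} \Big|^2 \, \frac{d\xi}{\xi} < +\infty.$$
However, the points $x_j$ are distinct, so that the integral over $[1,T]$ is equal to $\sum_j |c_j|^2 \ln T + O(1)$. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:liouville}}

We fix a countable dense set of points $a$ in the complement of the equator. For such a point and an integer $k \geq 1$, let $\boB_{a,k}$ be the set of admissible functions $V$ for which \eqref{LL} has a finite energy solution such that
\begin{itemize}
\item[(a)] $\sup_t E(m(t)) + \int_{-2}^2 \int_\R \en \, e^{2|x|/k} \, dx \, dt \leq k$;
\item[(b)] $m(\cdot, 0)$ meets $\boG a$;
\item[(c)] $|\partial_x m \times \partial_t m| \geq 1/k$ at all points $(x,0)$ where $\dist (m, \boG a) < 1/k$.
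\end{itemize}
We define
$$\boV_* := \boV \setminus \bigcup_{a,k} \boB_{a,k}.$$

\setcounter{step}{0}
\begin{step}
The set $\boV_*$ is a dense $G_\delta$ subset of $\boV$.
\end{step}

We first check that $\boB_{a,k}$ is closed among the admissible functions, for the $C^{12}$ norm. Let $V_j \in \boB_{a,k}$ converge to $V$, and let $m_j$ be corresponding solutions. By Propositions \ref{prop:compact} and \ref{prop:smooth}, a subsequence converges to a solution $m$ for $V$, and the convergence holds in $C^1_{\rm loc}(\R \times (-2,2))$. Conditions (a) and (c) pass to the limit. If $m_j(x_j,0) \in \boG a$, the H\"older bound shows that $V_j(m_j)$ is bounded from below on a disc of fixed radius about $(x_j,0)$. By (a), the points $x_j$ are bounded, so that (b) also passes to the limit.

Now let $W \in \boV$, and let $n \geq 13$ be any odd integer. By Proposition \ref{prop:singular}, the function $W_\eps$ of \eqref{singular} is not in $\boB_{a,k}$. In its definition, we replace $|m \times b|^n$ by $(|m \times b|^2 + s^2)^{n/2}$. For $s > 0$, we obtain elements of $\boV$ which converge to $W_\eps$ in $C^{n-1}$ as $s \to 0$. By closedness, they are not in $\boB_{a,k}$ for $s$ small. Since $\eps$ is arbitrarily small and $n$ is arbitrarily large, any neighbourhood of $W$ in $\boV$ meets the complement of $\boB_{a,k}$. The Baire theorem concludes this step.

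\begin{step}
\label{step:rank}
If $V \in \boV_*$ and $m$ is localized, then $\partial_x m \times \partial_t m = 0$ on $\R^2$.
\end{step}

The map $m$ is of class $C^3$ by Proposition \ref{prop:smooth}. Assume that it has rank two at a point of $\R \times (-T,T)$. Then the image of this strip contains a non-empty open subset $\mathcal O$ of the complement of the equator.

By the Sard theorem, the critical values of $m$ on $\R \times [-T,T]$ form a null set. By \eqref{vanish}, this set is closed in the complement of the equator. Since $\boG$ is finite, one of our points $a$ lies in $\mathcal O$ and has no such critical value in its orbit. After a translation in time, (b) holds. Condition (a) holds for $k$ large, and so does (c), by \eqref{vanish} and compactness. Thus $V \in \boB_{a,k}$, which is a contradiction.

\begin{step}
End of the proof.
\end{step}

Step \ref{step:rank} means that $\Im (\bar p q) = 0$, so that $\partial_x \alpha = 0$ by \eqref{compat}. Since $\alpha$ is integrable in $x$, it vanishes, that is,
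\begin{equation}
\label{equipartition}
|q|^2 = 2 V(m).
\end{equation}
In particular, $|\partial_x v| \leq |q| \leq A |v|$. At each time, either $v$ and $q$ vanish identically, or they vanish nowhere. If the first case occurs at all times, then $p = 0$ and $m$ is constant.

Otherwise, let $J$ be a maximal open interval of times at which the second case occurs. On $\R \times J$, we have $p = - c q$ for a real function $c$ of class $C^1$. By \eqref{frame} and \eqref{compat},
$$(\partial_t + c \, \partial_x) m = 0, \qquad (\partial_t + c \, \partial_x) q = - q \, \partial_x c.$$
Applying $\partial_t + c \, \partial_x$ to \eqref{equipartition} gives $|q|^2 \partial_x c = 0$. Hence $c$ depends only on $t$, and $m(x,t) = u(x - b(t))$ with $b' = c$. Equation \eqref{LL} now reads
$$u \times \big( u'' - \nabla V(u) \big) = c(t) \, u'.$$
As $u'$ does not vanish, $c$ is constant. Finally, $J$ has no finite endpoint, since the second case would still occur there by continuity. Therefore $m$ is a soliton. \qed

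\appendix
\section{Existence of finite energy solutions}

\begin{prop}
Let $V \in \boV$, and let $m^0 : \R \to \S^2$ have finite energy. There exists a finite energy solution $m$ such that $m(\cdot,0) = m^0$ and $E(m(t)) \leq E(m^0)$ for all $t \in \R$.
\end{prop}

\begin{proof}
By approximation and Proposition \ref{prop:compact}, we can assume that $m^0$ is smooth, and constant near $+\infty$ and near $-\infty$. We fix a parallel frame along $m^0$. We deal with positive times, the negative ones being similar, and we split the equation into two flows.

The first flow corresponds to $V = 0$. Equation \eqref{NLS} is then the cubic Schr\"odinger equation, which is globally well-posed in $H^k(\R)$ for any integer $k \geq 0$, and conserves the $L^2$ norm (see \cite{LP}). The frame $R$ is recovered from the compatible system \eqref{frame}.

The second flow is given, for each $x$, by the second line of \eqref{frame} with $p = -ig$ and $\alpha = V$. This is a smooth ordinary differential equation for $R$, on a compact manifold. Since $\partial_x \alpha = \Im (\bar p q)$, it keeps the frame parallel in $x$, and $i \partial_t q = (V + H) q$ by \eqref{compat}.

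Given $0 < \tau \leq 1$, we follow the first flow, and at each positive multiple of $\tau$ we apply the time-$\tau$ map of the second one. The jumps of $q$ have the form $\tau B_\tau(R) q$, where the functions $B_\tau$ are bounded in $C^\infty$. Hence $q$ is bounded in $L^2$ on bounded intervals of time, uniformly in $\tau$. The argument for \eqref{apriori} then bounds $q$ in $L^4_t L^\infty_x$. The Gagliardo-Nirenberg inequalities give
$$\| B_\tau(R) q \|_{H^k} \leq A \| q \|_{H^k}, \qquad \| |q|^2 q \|_{H^k} \leq A \| q \|_{L^\infty}^2 \| q \|_{H^k},$$
where $A$ depends on $k$ and $\| q \|_{L^2}$. By the Gronwall lemma, $q$ is bounded in each $H^k$ on bounded intervals of time, uniformly in $\tau$.

Along a sequence $\tau \to 0$, the frames converge locally uniformly, together with all their derivatives in $x$. Each jump of $R$ is equal to $\tau$ times the vector field of the second flow, up to $O(\tau^2)$. The limit is therefore a smooth solution to \eqref{frame}--\eqref{NLS}. It satisfies $\partial_t \en = \partial_x \Re (\bar p q)$, where $p$ is bounded and $q \in H^1$, locally uniformly in time. Its energy is thus conserved.
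\end{proof}

\end{document}
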